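\documentclass[oneside,12pt]{amsart}
\usepackage{amsfonts,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\def\RR{{\mathbb R}} \def\ZZ{{\mathbb Z}} \def\PP{{\mathbb P}}
\def\EE{{\mathbb E}} \def\QQ{{\mathbb Q}} \def\DD{{\mathbb D}}
\def\P{{\mathsf P}} \def\E{{\mathsf E}}
\def\cD{\mathcal D} \def\cE{\mathcal E} \def\cG{\mathcal G}
\def\cP{\mathcal P} \def\cW{\mathcal W}
\def\eps{\epsilon} \def\tr{\operatorname{tr}}
\def\prf{\noindent{\bf Proof: }}

\begin{document}
\title[Turbulent Brownian flows]{The randomness left by a turbulent Brownian flow is one-dimensional}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section*{Abstract}
We consider the equation $dX_t=W(dt,X_t)$ on $\RR^d$, $d\ge1$, where $W$ is the rough isotropic white noise of Kraichnan's model, in the phase where the Wiener solution is a diffusive flow of kernels. We show that, given $W$, all the martingales of the trajectory are continuous and are stochastic integrals with respect to a single real martingale, whatever $d$ is. The bracket of this martingale is strictly increasing and is carried by a set of Hausdorff dimension less than $1$. For passive scalars, we show that the matrix of anomalous dissipation measures has rank one, and that it is carried by a space-time set of Hausdorff dimension less than $d+1$. The increments of any two scalars advected by the same field are asymptotically proportional.

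\section{Introduction}
When a stochastic differential equation (SDE) has no strong solution, some randomness has to be added to the driving noise to produce a trajectory. The aim of this paper is to describe this randomness for the main example of the theory of stochastic flows of Le Jan and Raimond \cite{LJR02,LJR04}.

The question was answered by these authors for some equations on the line with one singular point. Tanaka's equation needs countably many coin tosses \cite{LJR06}. The interface equation of \cite{LJR14} needs nothing. The diffusive flow $K^+$ of \cite{LJR14} needs a Brownian motion, which moves the particle where the noise vanishes. Their theory was however made for turbulent transport, that is for Kraichnan's model \cite{Kr}, in which the noise is singular everywhere. Unless it is strongly compressible, a particle released at a point then spreads into a cloud, although there is no molecular diffusion \cite{BGK,GV,LJR02}. With any positive molecular diffusivity, the missing randomness is a $d$-dimensional Brownian motion. We prove that at zero diffusivity only one dimension is left, and that it runs on a fractal clock.

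This has a meaning for transported fields. The value of a passive scalar along a trajectory is a martingale given the noise, and its variance is the dissipated energy \cite{DE}. Drivas, Galeati and Pappalettera \cite{DGP} studied the corresponding dissipation measure, computed its mean, and found the exact $L^2$ regularity of the scalar. Turbulent dissipation has long been expected to concentrate on a fractal set \cite{Ma}; see \cite{DI} for consequences of this hypothesis. Recent results on intermittency concern the regularity of the solution map \cite{BP} and structure functions in self-similar random flows \cite{An}. As far as we know, it had not been proved that the dissipation measure of Kraichnan's model is singular. We show that its dimension is not full, and that the joint dissipation of several scalars has rank one.

The closest results belong to another field. Kusuoka \cite{Ku} proved that Brownian motion on a Sierpinski gasket has singular energy measures and martingale dimension one (in the sense of \cite{DV}), and Hino \cite{Hi} developed a blow-up method for other fractals. From Hino we take the idea of freezing the matrix of densities of the energy measures.

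The rest of the argument can be described as follows. This matrix is almost continuous, like any measurable function, so it hardly depends on the noise in a very short time interval. But it must agree with the covariance of the scalars in the cloud created during that interval. With a probability that does not depend on the scale, the noise cuts the cloud into two small pieces and moves them apart. The covariance is then almost of rank one, and so the matrix has rank one. The same event makes the dissipation uneven at every scale, and this lowers its dimension.

\section{Notation, definitions and results.}
\subsection{Notation}
\begin{itemize}
\item We fix $d\ge1$ and $\xi\in(0,2)$, and set $\gamma=2-\xi$.
\item $\Pi_k$ is the orthogonal projection on $\RR k$. For matrices, $A:B=\sum A_{ij}B_{ij}$ and $|A|$ is the operator norm.
\item $D_rg(x)=g(x+r)-g(x)$.
\item $\cW_2$ is the quadratic Wasserstein distance, and $\|\nu\|$ is the total variation of a signed measure $\nu$.
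\item The letter $c$ denotes constants which, unless otherwise stated, depend only on the covariance $C$ below and on their subscripts. The symbols $o$ and $O$ may depend on all the data that have been fixed.
\end{itemize}

\subsection{Definition: the white noise}
Let
$$C(x)=\int_{\RR^d}\frac{e^{ik\cdot x}}{(1+|k|^2)^{(d+\xi)/2}}\Big(a\,\Pi_k+\frac b{d-1}(I-\Pi_k)\Big)dk,$$
where $a,b\ge0$ are such that $C(0)=I$ (when $d=1$, $b=0$ and the second term is omitted). The noise is incompressible when $a=0$. Set $Q=I-C$. Then $Q(r)=Q_L(|r|)\Pi_r+Q_N(|r|)(I-\Pi_r)$, with $Q_L(\rho)\sim c_L\rho^\xi$ and $Q_N(\rho)\sim c_N\rho^\xi$ as $\rho\to0$, and $c_L,c_N>0$. In the whole paper we assume that
\begin{equation}\label{phase}
(d-1)c_N>(\xi-1)c_L,\qquad\hbox{that is}\qquad \frac a{a+b}<\frac d{\xi^2}.
\end{equation}
This is the diffusive phase (see \cite{GV} and Section 10 of \cite{LJR02}). It contains all the incompressible cases, all the cases with $d\ge4$, and the flows on the line with $\xi<1$.

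Let $W$ be the continuous centered Gaussian field with $\E[W_s(x)\otimes W_t(y)]=(s\wedge t)C(x-y)$. Its law $\P$ lives on the space $\Omega$ of continuous fields vanishing at time $0$, on which we fix a bounded metric for locally uniform convergence. We write $W=\sum_k\sigma_kW^k$, where $(\sigma_k)$ is an orthonormal basis of the reproducing space $H$ of $C$ and the $W^k$ are independent Brownian motions. We set $W^{(s)}_t=W_{s+t}-W_s$.

\subsection{Definition: the Wiener solution and its trajectories}
We use the following result (Sections 3 and 4 of \cite{LJR02}, Sections 5 and 6 of \cite{LJR04}; see also Section 3.1 of \cite{LJR14}). There is a unique flow of Markov kernels $K$, with $K_{s,t}$ a function of the increments of $W$ in $[s,t]$, such that for all $f\in C^2_0(\RR^d)$
$$K_{s,t}f(x)=f(x)+\sum_k\int_s^tK_{s,u}(\sigma_k\cdot\nabla f)(x)\,dW^k_u+\frac12\int_s^tK_{s,u}\Delta f(x)\,du.$$
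It is called the Wiener solution. By uniqueness, it is covariant under time shifts and isometries. So we take a jointly measurable version of $\mu_t=K_{0,t}(0)$, and we let $K_{s,t}(x)$ be the translate by $x$ of $\mu_{t-s}$ evaluated at the noise $W^{(s)}(x+\cdot)$. Translations act continuously on $L^2(\P)$, and the $n$-point semigroups $\E[K_{0,t}^{\otimes n}]$ are Feller.

A {\it trajectory} is a continuous process $X$ which, given $W$, is Markovian with transition kernels $K_{s,t}$. We denote by $\PP_x$ the law of $(W,X)$ when $X_0=x$, and by $\PP$ the $\sigma$-finite measure $\int\PP_x\,dx$. The corresponding integrals are $\EE_x$ and $\EE$. In the filtration generated by $W$ and by conditionally independent trajectories, $W$ is still a white noise. Each trajectory is there a Brownian motion with $d\langle X,W^k\rangle=\sigma_k(X)dt$, so that
$$dX_t=\sum_k\sigma_k(X_t)\,dW^k_t .$$
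We will study another filtration, in which the whole noise is known at time $0$. It is the usual augmentation of
$$\cG_t=\sigma(W)\vee\sigma(X_u;\ u\le t).$$

\subsection{Definition: scalars and their dissipation}
For $f\in L^2(\RR^d)$ and $t\le T$, set $\theta_t=K_{t,T}f$. Read backward in time, $\theta$ is the passive scalar with initial value $f$. Let $M=M^{f,T}$ be the c\`adl\`ag $\cG$-martingale $\EE[f(X_T)|\cG_t]$. When $f\in C_c(\RR^d)$, the Feller property shows that $t\mapsto\theta_t(X_t)$ is continuous in $L^2$, under $\PP$ and under every $\PP_x$. Thus $M_t=\theta_t(X_t)$ a.s.\ for each $t$, the Markov property holds in the augmented filtration, and $M$ has no jump at a fixed time.

For $f_1,f_2\in L^2(\RR^d)$, with martingales $M^1,M^2$, the {\it dissipation matrix} is the random measure on $[0,T]\times\RR^d$ given by
$$\cD_{ij}(\psi)=\int_{\RR^d}\EE_x\Big[\int_0^T\psi(t,X_t)\,d[M^i,M^j]_t\,\Big|\,W\Big]dx .$$

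\begin{remark}\rm
Suppose that $a=0$, so that $K$ preserves Lebesgue measure. For a subdivision $(u_k)$ of $[s,t]$ with small mesh, $\cD_{11}(1_{(s,t]}\psi)$ is approximated by
$$\sum_k\int\psi(x)\big(K_{u_k,u_{k+1}}\theta_{u_{k+1}}^2-\theta_{u_k}^2\big)(x)\,dx .$$
So $\cD_{11}$ is the defect in the transport equation for $\theta^2$. Up to time reversal and normalization, it is the anomalous dissipation measure of \cite{DGP}. It is not zero unless $f_1=0$ (Theorem 1.1 of \cite{DGP}). This remark is not used in the proofs.
\end{remark}

\subsection{Statement of the main Theorems}
In the first two statements, $\beta>0$ depends only on $C$.

\begin{theorem}\label{thm1}
For every $x\in\RR^d$, the following holds under $\PP_x$.
\begin{description}
\item[(i)] All $\cG$-martingales are continuous.
\item[(ii)] There is a real $\cG$-martingale $N$ such that every $Z\in L^2(\cG_\infty)$ can be written, with $h$ predictable,
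$$Z=\EE_x[Z|W]+\int_0^\infty h_t\,dN_t .$$
\item[(iii)] Almost surely, $\langle N\rangle$ is strictly increasing and $d\langle N\rangle$ is carried by a set of Hausdorff dimension at most $1-\beta$.
\end{description}
\end{theorem}

\begin{theorem}\label{thm2}
Let $f_1,f_2\in L^2(\RR^d)$. Almost surely:
\begin{description}
\item[(i)] the density of $\cD$ with respect to $\tr\cD$ has rank one, $\tr\cD$-almost everywhere;
\item[(ii)] $\cD$ is carried by a subset of $[0,T]\times\RR^d$ of Euclidean Hausdorff dimension at most $d+1-\beta$.
\end{description}
\end{theorem}

Since rank one can be tested on principal $2\times2$ minors, (i) holds for any number of scalars. The next statement involves only the scalars. Their increments $D_r\theta$ are of exact order $|r|^{\gamma/2}$ in $L^2$ (see \cite{DGP} or Corollary \ref{cor}).

\begin{theorem}\label{thm3}
Let $f_1,f_2\in L^2(\RR^d)$, with scalars $\theta^1,\theta^2$. As $r,r'\to0$,
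$$\E\int_0^T\!\!\int_{\RR^d}\big|D_r\theta^1_t\,D_{r'}\theta^2_t-D_r\theta^2_t\,D_{r'}\theta^1_t\big|\,dx\,dt=o\big(|r|^{\gamma/2}|r'|^{\gamma/2}\big).$$
\end{theorem}

\begin{remark}\rm
Theorem \ref{thm1} implies that there is no $\cG$-Brownian motion. We do not determine the exact dimensions, and we do not claim that $W$ and $N$ generate $\cG$.
\end{remark}

\section{General results.}
\subsection{The two-point motion.}
Let $X,X'$ be conditionally independent trajectories, started from $0$ unless otherwise stated. Then $R=X-X'$ is a Feller process and a martingale, with $d\langle R\rangle=2Q(R)dt$. Let $T_\rho=\inf\{t;\ |R_t|=\rho\}$. The estimates of this subsection and of the next one are close to those of \cite{LJR02,DGP}; we prove the forms that we need.

\begin{lemma}\label{two}
There are $\chi,\rho_0>0$ such that:
\begin{description}
\item[(a)] $\E\sup_{u\le t}|R_u|^p\le c_p(|R_0|^p+t^{p/\gamma})$, for all $p>0$ and all starting points;
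\item[(b)] $\E|R_t|^{-\chi}\le c\,t^{-\chi/\gamma}$ for $0<t\le1$;
\item[(c)] $\E T_\rho\le c\rho^\gamma$ for $\rho\le\rho_0$.
\end{description}
\end{lemma}
\prf Let $y<\infty$ be the left-hand side of (a). Since $|Q(r)|\le c|r|^\xi$, the inequalities of Burkholder and Jensen give $y\le c_p(|R_0|^p+t^{p/2}y^{\xi/2})$. This proves (a).

By \eqref{phase} there is $q\in(0,\gamma)$ with $(q-1)c_L+(d-1)c_N>0$. Note that $q+d>2$. Set $\chi=\gamma-q$ and $\phi_\eps(r)=(|r|^2+\eps^2)^{q/2}$. For some $\rho_0\le1$ and all $|r|\le\rho_0$,
\begin{equation}\label{lyap}
Q:\nabla^2\phi_\eps\ge c^{-1}|r|^\xi(|r|^2+\eps^2)^{q/2-1},\qquad \Delta\phi_\eps\ge c^{-1}(|r|^2+\eps^2)^{q/2-1}.
\end{equation}
For $|r|>\rho_0$, $\nabla^2\phi_\eps$ is bounded uniformly in $\eps$.

Let $W',W''$ be independent copies of $W$. Let $R^\kappa$ be the difference of two conditionally independent trajectories, driven by $\sqrt{1-\kappa}\,W+\sqrt\kappa\,W'$ and by $\sqrt{1-\kappa}\,W+\sqrt\kappa\,W''$. Then $d\langle R^\kappa\rangle=2(\kappa I+(1-\kappa)Q(R^\kappa))dt$. Apply It\^o's formula to $\phi_\eps(R^\kappa)$ and let $\eps\to0$. With $0^{-\chi}=\infty$, we get
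$$\E\int_0^t|R^\kappa_u|^{-\chi}du\le c\,(\E|R^\kappa_t|^q+t).$$
In the expectation of a product of functions of the two trajectories, the term coming from the $n$th Wiener chaos is multiplied by $(1-\kappa)^n$. So $R^\kappa_u\to R_u$ in law as $\kappa\to0$, with bounded second moments. Fatou's lemma and (a) give, for $t\le1$,
\begin{equation}\label{occ}
\E\int_0^t|R_u|^{-\chi}du\le c\,t^{1-\chi/\gamma}.
\end{equation}
By isotropy, $|R|$ is a continuous strong Markov process on $[0,\infty)$. Two copies can be glued when they meet, so $|R_t|$ is stochastically increasing in $t$. Thus \eqref{occ} implies (b). It also shows that $R$ spends no time at $0$. It\^o's formula for $\phi_\eps(R)$ stopped at $T_\rho$ and \eqref{lyap} then give $\rho^{-\chi}\E T_\rho\le c\rho^q$, which is (c). \qed

\subsection{Increments of the scalars.}
Until Section \ref{end}, we fix $f_1,f_2\in C_c(\RR^d)$ and times $T\le T_1\wedge T_2$. We set $\theta=(\theta^1,\theta^2)$, with $\theta^i_t=K_{t,T_i}f_i$, and $M=(M^{f_1,T_1},M^{f_2,T_2})$. We work on $[0,T]$ under $\PP$. The case of one scalar is $f_2=0$, $T_1=T$.

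Let $\cE=[0,T]\times\RR^d\times\Omega$, with the sum metric and the measure $\nu_0=dt\,dx\,\P(dw)$. For $e=(t,x,w)$ we write $e+y=(t,x+y,w)$. We view $\theta$ as a function on $\cE$, so that $\theta_t(x)=\theta(t,x,W^{(t)})$. The process
$$\Xi_t=(t,X_t,W^{(t)})$$
is continuous and $\cG$-adapted. Under $\PP$, the law of $(X_t,W^{(t)})$ is $dx\,\P(dw)$.

\begin{lemma}\label{besov}
For all $r$, $\int|D_r\theta|^2d\nu_0\le c\,|r|^\gamma\sum_i(1+T_i)\|f_i\|_2^2$. Moreover $\sup_t\E\|D_r\theta_t\|_2^2\to0$ as $r\to0$.
\end{lemma}
\prf It is enough to consider one scalar. Let $g(r)=\int f(x)f(x+r)dx$, and denote by $\E_r$ the expectation when $R_0=r$. By translation invariance,
$$\E\|D_r\theta_t\|_2^2=2\big(\E_0g(R_{T-t})-\E_rg(R_{T-t})\big).$$
The second claim follows from the Feller property. Let $h(r)=\E_r\int_0^Tg(R_u)du$. By isotropy and the strong Markov property, the mean of $h$ on the sphere of radius $\rho$ is $\E_0\int_{T_\rho}^{T_\rho+T}g(R_u)du$. It differs from $h(0)$ by at most $2\|f\|_2^2\,\E T_\rho$. So the first claim holds on average over spheres, by Lemma \ref{two}(c) (it is trivial for $\rho>\rho_0$). Finally $r\mapsto\|D_r\theta\|_{L^2(\nu_0)}$ is subadditive. Write $r=r'+(r-r')$ and average over $|r'|\le|r|$ to conclude. \qed

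\subsection{Measures associated with the brackets.}
Define finite measures on $\cE$ by
$$\nu_{ij}(F)=\EE\int_0^TF(\Xi_u)\,d[M^i,M^j]_u,\qquad \nu_3(F)=\EE\sum_{u\le T}F(\Xi_u)(\Delta M^1_u)^3,$$
and set $\nu=\nu_{11}+\nu_{22}$. A {\it test polynomial} is a function
$$\Phi(e;y)=A(e):y^{\otimes2}+\alpha(e)\,y_1^3,\qquad e\in\cE,\ y\in\RR^2,$$
with $A$ and $\alpha$ bounded and continuous. We associate with it the signed measure $\nu_\Phi=\sum A_{ij}\nu_{ij}+\alpha\nu_3$ and the process
$$B^\Phi_t=\int_0^tA(\Xi_u):d[M]_u+\sum_{u\le t}\alpha(\Xi_u)(\Delta M^1_u)^3 .$$
For $y_u=M^1_u-M^1_s$, It\^o's formula reads $y^3=3\int y_-^2dy+3\int y_-d[y]+\sum(\Delta y)^3$. Hence, if $e$ is $\Xi_s$ or $(t,X_s,W^{(t)})$, both of which are $\cG_s$-measurable,
\begin{equation}\label{ito}
\big|\EE[\Phi(e;M_t-M_s)-(B^\Phi_t-B^\Phi_s)\,|\,\cG_s]\big|\le\EE\Big[\int_s^t\omega_{t-s}(u)\,d\tr[M]_u\,\Big|\,\cG_s\Big].
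\end{equation}
Here $\omega_\tau(u)$ accounts for the oscillation of the coefficients around $\Xi_u$ and for $\sup_{u-\tau\le s<u}|M_{u-}-M_s|$. It is uniformly bounded and tends to $0$ with $\tau$, for every $u$ and every path. By dominated convergence, the right-hand sides of \eqref{ito} tend to $0$ in $L^1$ when they are summed over a subdivision of vanishing mesh. The same is true when $t=s+\tau$ and they are integrated against $\tau^{-1}ds$.

The next lemma shows that $\nu_\Phi$ keeps all the information on $B^\Phi$.

\begin{lemma}\label{forget}
Let $\zeta$ be a bounded continuous function of $(W,X_{\cdot\wedge s})$. There is a continuous function $\bar\zeta$ on $\{(u,y,w)\in\cE;\ u\ge s\}$, bounded by $\sup|\zeta|$, such that $\EE[\zeta|\Xi_u]=\bar\zeta(\Xi_u)$ for $u\ge s$. For every test polynomial and $t>s$,
\begin{equation}\label{motoo}
\EE[\zeta\,(B^\Phi_t-B^\Phi_s)]=\int1_{\{s<u\le t\}}\,\bar\zeta\,d\nu_\Phi .
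\end{equation}
\end{lemma}
\prf Take $(W,X)$ with law $\PP_0$ and translate both by $y-X_u$. Then replace the increments of the noise after time $u$ by those of $w$. Let $\bar\zeta(u,y,w)$ be the mean of $\zeta$ evaluated at the result. It is continuous by dominated convergence. It is the conditional expectation, by the change of variable $x=y-X_u$ in $\int\PP_x\,dx$.

For $s\le u<u'$, $\zeta$ is $\cG_u$-measurable and $\EE[\Phi(\Xi_u;M_{u'}-M_u)|\cG_u]$ is a function of $\Xi_u$. Thus
$$\EE[\zeta\,\Phi(\Xi_u;M_{u'}-M_u)]=\EE[\bar\zeta(\Xi_u)\Phi(\Xi_u;M_{u'}-M_u)].$$
Sum over a subdivision of $[s,t]$, and apply \eqref{ito} to $\Phi$ and to $\bar\zeta\Phi$. \qed

\medskip
For a probability measure $\mu$ on $\RR^d$, set
$$\Phi_\mu(e)=\int\Phi\Big(e;\ \theta(e+y)-\int\theta(e+y')\mu(dy')\Big)\mu(dy).$$

\begin{lemma}\label{avg}
Let $\Phi$ be a test polynomial. With $\E$ acting on $\mu_\tau$ only,
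$$\lim_{\tau\to0}\frac1\tau\,\E\int_{t\ge\tau}\Phi_{\mu_\tau}d\nu_0=\nu_\Phi(1),\qquad
\limsup_{\tau\to0}\frac1\tau\,\E\int_{t\ge\tau}|\Phi_{\mu_\tau}|\,d\nu_0\le\|\nu_\Phi\| .$$
\end{lemma}
\prf Let $t=s+\tau$, $e=(t,X_s,W^{(t)})$, and let $\mu$ be $K_{s,t}(X_s)$ translated by $-X_s$. Then $\EE[\Phi(e;M_t-M_s)|\cG_s]=\Phi_\mu(e)$. Moreover $\mu$ is independent of $e$ and is distributed like $\mu_\tau$. So the first claim follows from \eqref{ito}.

By \eqref{ito} again, $\EE[B^\Phi_t-B^\Phi_s|\cG_s]$ is a function of $\Xi_s$. Its $L^1$ norm is the supremum of the left-hand side of \eqref{motoo} over continuous $\zeta$ with $|\zeta|\le1$. It is therefore at most $|\nu_\Phi|(s<u\le t)$. Integrating against $\tau^{-1}ds$ gives the second claim. \qed

\section{Cutting a kernel in two.}
\subsection{A support estimate which is uniform in the scale.}
From now on $\lambda=\tau^{1/\gamma}$. This is the size of the cloud $\mu_\tau$, which is much smaller than its displacement $\sqrt\tau$.

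\begin{proposition}\label{split}
For every $p\in(0,1)$ there is $c_p$ with the following property. For every $L\ge1$ there is $\pi_L=\pi_L(p)>0$ such that, for all small enough $\tau$ and all $r$ with $0<|r|\le L\lambda$, the measure $\mu=\mu_\tau$ satisfies with probability at least $\pi_L$:
\begin{equation}\label{cut}
\cW_2\big(\mu,\ p\delta_z+(1-p)\delta_{z+r}\big)\le c_p\lambda\quad\hbox{for some $z$ with }|z|\le\tau^{1/4}.
\end{equation}
\end{proposition}
\prf Write $r=l\lambda\hat r$, with $|\hat r|=1$ and $l\le L$. By isotropy we may fix $\hat r$. We will choose $h>0$, then a vector field $v$, then $\eta\in(0,1/2)$, all independent of $\tau$ and $l$. Set $s=(1-\eta)\tau$. The barycenter of $\mu_t$ is $m_t=\sum_k\int_0^t\mu_u(\sigma_k)dW^k_u$.

\smallskip
{\it Step 1: where to cut.} The direction of $R_s$ is uniform and independent of $|R_s|$. So, by Lemma \ref{two}(b), $\P(|R_s\cdot\hat r|<2h\lambda)\to0$ as $h\to0$, uniformly in $\tau\le1$ and $s\in[\tau/2,\tau]$. In particular $\mu_s$ a.s.\ charges no hyperplane orthogonal to $\hat r$. Let $Z_s$ be the point of the line $m_s+\RR\hat r$ given by the smallest $p$-quantile of $\mu_s$ in this direction. Set $Y_s=(X_s-Z_s)/\lambda$ and $\iota=1_{\{Y_s\cdot\hat r>0\}}$. Then $\P(\iota=0|W)=p$. Chebyshev's inequality and Lemma \ref{two}(a) give $\E|Y_s|^2\le c_p$. By the Cauchy--Schwarz inequality,
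$$\P(|Y_s\cdot\hat r|<h)\le\P(|R_s\cdot\hat r|<2h\lambda)^{1/2}.$$
We choose $h$ so that this is at most $L^{-2}$.

\smallskip
{\it Step 2: the vector field.} Take $\varphi$ smooth, supported in the ball $B(0,3L)$, and equal to $\pm1/2$ near $\{\pm y\cdot\hat r\ge h,\ |y|\le2L\}$. If $a>0$, set $v=\nabla(\varphi(y)\,y\cdot\hat r)$. Otherwise $d\ge2$; take a unit vector $n\perp\hat r$, and set $\psi=\varphi(y)\,y\cdot n$ and $v=(\partial_n\psi)\hat r-(\partial_{\hat r}\psi)n$, which is divergence free. In both cases $v=\pm\hat r/2$ on the two sets above, and $v\in H$. The norm of $H$ on such fields is a multiple of the Sobolev norm of order $(d+\xi)/2$, so
$$\|v(\cdot/\lambda)\|_H^2\le c_v\lambda^{-\xi}\qquad(\lambda\le1).$$
Let $\Psi$ be the time-one map of the flow of $lv$. Then $|\Psi(y)-y|\le6L$ for all $y$, and $\Psi(y)=y\pm l\hat r/2$ if $\pm y\cdot\hat r\ge h$ and $|y|\le L$. By Step 1, and since $L^2\P(|Y_s|>L)\le\E|Y_s|^2$,
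\begin{equation}\label{det}
\E\big|\Psi(Y_s)-(\iota-\tfrac12)l\hat r\big|^2\le c_p .
\end{equation}
This constant does not depend on $L$.

\smallskip
{\it Step 3: change of measure.} For $t\in[s,\tau]$, set
$$g_t(x)=\frac{|r|}{\eta\tau}\,v\Big(\frac{x-Z_t}\lambda\Big),\qquad Z_t=Z_s+m_t-m_s-\int_s^t\mu_u(g_u)\,du .$$
This is a Lipschitz equation for $Z$, and its solution is adapted to $W$. As $\lambda^{2-\xi}=\tau$, we have $\int_s^\tau\|g_t\|_H^2dt\le c_vL^2/\eta$. Let $\QQ$ be the probability under which $d\tilde W=dW-g_t1_{[s,\tau]}(t)dt$ is a white noise. Its density depends only on $W$, so the conditional law of the trajectories given $W$ is unchanged. The second moment of this density is at most $\exp(c_vL^2/\eta)$.

Under $\QQ$, $dZ_t=\sum_k\mu_t(\sigma_k)d\tilde W^k_t$. Thus $Y_t=(X_t-Z_t)/\lambda$ satisfies
$$Y_t=Y_s+\frac l{\eta\tau}\int_s^tv(Y_u)du+N_t,\qquad dN_t=\frac1\lambda\sum_k\big(\sigma_k(X_t)-\mu_t(\sigma_k)\big)d\tilde W^k_t .$$
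Let $N^*=\sup_{[s,\tau]}|N|$, which is in $L^2(\QQ)$. We have $\sum_k|\sigma_k(x)-\sigma_k(x')|^2\le c|x-x'|^\xi$. So the inequalities of Doob and Jensen give
$$\E_\QQ N^{*2}\le c\lambda^{-2}\int_s^\tau\E_\QQ|X_t-X'_t|^\xi dt\le c\eta\big(1+\sup_t\E_\QQ|Y_t|^2\big)\le c_{p,L,v}\,\eta\,(1+\E_\QQ N^{*2}).$$
By Gronwall's lemma, $|Y_\tau-\Psi(Y_s)|\le e^{L\|\nabla v\|_\infty}N^*$. We choose $\eta$ so small that this has norm at most $1$ in $L^2(\QQ)$.

Set $z=Z_\tau-r/2$. Since $\QQ=\P$ up to time $s$, \eqref{det} gives $\E_\QQ|X_\tau-z-\iota r|^2\le c_p\lambda^2$. Given $W$, the pair $(X_\tau,z+\iota r)$ is a coupling of the two measures in \eqref{cut}. So the inequality on $\cW_2$ holds, for a suitable $c_p$, with $\QQ$-probability at least $1/2$. Its $\P$-probability is then at least $\frac14\exp(-c_vL^2/\eta)$. On this event $|z-m_\tau|\le(c_p+L)\lambda$. Finally $\lambda\le\sqrt\tau$ and $\P(|m_\tau|>\tau^{1/4}/2)\to0$, which gives the bound on $z$. \qed

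\subsection{From the brackets to the increments.}
A {\it weight} is a bounded Lipschitz function $F\ge0$ on $\cE$. Set
$$S_F(r)=\int F|D_r\theta|^2d\nu_0,\qquad\Lambda_F=\limsup_{r\to0}|r|^{-\gamma}S_F(r).$$
By Lemma \ref{besov}, $\Lambda_F$ is finite. As $S_F$ is bounded, for every $\eps>0$
\begin{equation}\label{SF}
S_F(r)\le(\Lambda_F+\eps)|r|^\gamma+O(|r|^2)\qquad(r\in\RR^d).
\end{equation}
The term in $|r|^2$ will be negligible, because $\lambda^2=o(\tau)$. For a test polynomial $\Phi$, set
$$\Phi^p(e)=A(e):(D_r\theta(e))^{\otimes2}+(2p-1)\alpha(e)(D_r\theta^1(e))^3 .$$
In the next two statements, $A$ and $\alpha$ are Lipschitz, and $F$ is a weight with $|A|+|\alpha|\le F$. The constant $c_p$ may depend on $\|f_1\|_\infty$ if $\alpha\ne0$.

\begin{lemma}\label{frozen}
Fix $p$ and $L\ge1$. Uniformly in $|r|\le L\lambda$ and in $(\mu,z)$ satisfying \eqref{cut},
$$\int\big|\Phi_\mu(e-z)-p(1-p)\Phi^p(e)\big|\,\nu_0(de)\le c_p\Lambda_FL^{\gamma/2}\tau+o(\tau).$$
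\end{lemma}
\prf Let $(Y,Y')$ be an optimal coupling of $\mu$ and $\mu'=p\delta_z+(1-p)\delta_{z+r}$. Let $U(e)$ and $U'(e)$ be the variables $\theta(e+Y)$ and $\theta(e+Y')$, centered for this coupling. Denote by $\|\cdot\|$ the $L^2$ norm for the product of $F\nu_0$ and of the coupling. We translate $e$ by $Y'$. This changes $F$ by $O(\tau^{1/4})$, so Lemma \ref{besov} and \eqref{SF} give
$$\|U-U'\|^2\le\E S_F(Y-Y')+O(\tau^{1/4})\E|Y-Y'|^\gamma\le c_p\Lambda_F\tau+o(\tau).$$
In the same way, $\|U'\|^2\le\Lambda_FL^\gamma\tau+o(\tau)$. We also have
$$|\Phi(e;U)-\Phi(e;U')|\le c_pF(e)|U-U'|(|U|+|U'|).$$
Hence $\int|\Phi_\mu-\Phi_{\mu'}|d\nu_0\le c_p\Lambda_FL^{\gamma/2}\tau+o(\tau)$.

Now $U'(e-z)$ equals $-(1-p)D_r\theta(e)$ with probability $p$, and $pD_r\theta(e)$ with probability $1-p$. So $\Phi_{\mu'}(e-z)$ is $p(1-p)\Phi^p(e)$, with $A$ and $\alpha$ evaluated at $e-z$ instead of $e$. This last change costs $O(\tau^{1/4}|r|^\gamma)=o(\tau)$. \qed

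\begin{proposition}\label{main}
For all $p\in(0,1)$ and $L\ge1$,
$$\limsup_{r\to0}|r|^{-\gamma}\int|\Phi^p|\,d\nu_0\le c_p\big(\pi_L^{-1}\|\nu_\Phi\|+L^{-\gamma/2}\Lambda_F\big).$$
\end{proposition}
\prf Define $\tau$ by $|r|=L\lambda$. By the second claim of Lemma \ref{besov}, the times $t<\tau$ contribute $o(\tau)$ to $\int|\Phi^p|d\nu_0$. Proposition \ref{split} and Lemma \ref{frozen} therefore give
$$\E\int_{t\ge\tau}|\Phi_{\mu_\tau}|\,d\nu_0\ge\pi_L\Big(p(1-p)\int|\Phi^p|\,d\nu_0-c_p\Lambda_FL^{\gamma/2}\tau-o(\tau)\Big).$$
By Lemma \ref{avg}, the left-hand side is at most $\tau\|\nu_\Phi\|+o(\tau)$. Divide by $\pi_L|r|^\gamma=\pi_LL^\gamma\tau$. \qed

\medskip
The point is that the second term can be made small before $\Phi$ is chosen.

\begin{corollary}\label{cor}
For every weight $F$, we have $c^{-1}\nu(F)\le\Lambda_F\le c\,\nu(F)$. Moreover there is $L_*$, depending only on $C$, such that if $\nu(F)>0$, then for all small $\ell$ there is $r$ with $|r|\le L_*\ell$ and $S_F(r)\ge\nu(F)\ell^\gamma$.
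\end{corollary}
\prf Take $\Phi=F|y|^2$ and $p=1/2$. For $L$ large, the term $\Lambda_F$ in Proposition \ref{main} is absorbed by the left-hand side. Thus $\Lambda_F\le c\,\nu(F)$.

For this $\Phi$, $\E\,\Phi_{\mu_\tau}(e)=\frac12F(e)\E|\theta(e+X_\tau)-\theta(e+X'_\tau)|^2$. Translating $e$ by $X'_\tau$ costs $O(\E|X'_\tau||R_\tau|^\gamma)=o(\tau)$ after integration, and the times $t<\tau$ contribute $o(\tau)$. So Lemma \ref{avg} gives
\begin{equation}\label{yaglom}
\E S_F(R_\tau)=2\tau\,\nu(F)+o(\tau).
\end{equation}
With \eqref{SF} and Lemma \ref{two}(a), this implies $\nu(F)\le c\Lambda_F$. Now take $\tau=\ell^\gamma$. The event $\{|R_\tau|>L_*\ell\}$ contributes at most $c\,\nu(F)L_*^{\gamma-2}\tau+o(\tau)$ to \eqref{yaglom}. The last claim follows when $cL_*^{\gamma-2}\le1/2$. \qed

\section{Continuity and rank one.}
In this section $c'$ may depend on the scalars. We use that bounded Lipschitz functions are dense in $L^1$ of a finite Borel measure on $\cE$.

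\begin{proposition}\label{cont}
$M$ is continuous, $\PP$-a.e.
\end{proposition}
\prf We consider one scalar $f$. We have $\nu_3=g\nu$, with $|g|\le2\|f\|_\infty$. Let $\tilde g$ be Lipschitz, with the same bound and with $\nu(|g-\tilde g|)\le\eps$. For $\Phi=y^3-\tilde gy^2$ we have $\|\nu_\Phi\|\le\eps$, and
$$\Phi^{2/3}-\Phi^{1/3}=\tfrac23(D_r\theta)^3 .$$
Apply Proposition \ref{main} with $F$ constant, for $p=1/3$ and $p=2/3$. Letting $\eps\to0$ and then $L\to\infty$, we get $\int|D_r\theta|^3d\nu_0=o(|r|^\gamma)$. By Jensen's inequality and Lemma \ref{two}(a),
$$\frac1\tau\int_0^{T-\tau}\EE|M_{s+\tau}-M_s|^3ds\le\frac1\tau\,\E\int|D_{R_\tau}\theta|^3d\nu_0\longrightarrow0 .$$
By Fatou's lemma, the lower limit of the left-hand side is at least $\EE\sum_{0<u<T}|\Delta M_u|^3$. There is no jump at the fixed time $T$. \qed

\begin{proposition}\label{rank}
There is a Borel function $G$ on $\cE$, whose values are matrices of rank one, such that $\PP$-a.e.
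$$d\langle M\rangle_u=G(\Xi_u)\,d\tr\langle M\rangle_u .$$
Moreover $\int|\det(D_r\theta,D_{r'}\theta)|\,d\nu_0=o(|r|^{\gamma/2}|r'|^{\gamma/2})$ as $r,r'\to0$.
\end{proposition}
\prf Write $\nu_{ij}=G_{ij}\nu$. The density $G$ takes its values in the compact convex set of nonnegative symmetric matrices of trace one. Let $\tilde G$ be a Lipschitz function with values in this set and with $\nu(|G-\tilde G|)\le\eps$. For $\Phi=y_iy_j-|y|^2\tilde G_{ij}$ we have $\|\nu_\Phi\|\le\eps$. Proposition \ref{main} with $F$ constant gives
\begin{equation}\label{align}
\limsup_{r\to0}|r|^{-\gamma}\int\big|(D_r\theta)^{\otimes2}-|D_r\theta|^2\tilde G\big|\,d\nu_0\le c'(\pi_L^{-1}\eps+L^{-\gamma/2}).
\end{equation}
Let $\lambda_-$ denote the smallest eigenvalue. It is a $1$-Lipschitz function of the matrix and vanishes at $y^{\otimes2}$. So $F=\lambda_-(\tilde G)$ is a weight, and $F|D_r\theta|^2$ is bounded by the integrand in \eqref{align}. By Corollary \ref{cor},
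$$\nu(\lambda_-(G))\le\eps+\nu(F)\le\eps+c\Lambda_F\le\eps+c'(\pi_L^{-1}\eps+L^{-\gamma/2}).$$
Let $\eps\to0$ and then $L\to\infty$. We get that $G$ has rank one $\nu$-a.e.

Let $n$ be a Borel unit vector in the kernel of $G$. The nonnegative variable $\int n(\Xi)^{\otimes2}:d\langle M\rangle$ has zero integral under $\PP$. So the density of $d\langle M\rangle$ with respect to its trace has $n(\Xi)$ in its kernel, and is equal to $G(\Xi)$.

For the last claim, let $y=D_r\theta$ and $y'=D_{r'}\theta$. We have
$$|\det(y,y')|=|y||y'|\,|\Pi_y-\Pi_{y'}|\le|y||y'|\big(|\Pi_y-\tilde G|+|\Pi_{y'}-\tilde G|\big),$$
and $|y|^2|\Pi_y-\tilde G|^2$ is at most twice the integrand in \eqref{align}. We conclude with the Cauchy--Schwarz inequality, Lemma \ref{besov} and \eqref{align}. \qed

\section{The dimension of the dissipation.}
In this section there is one scalar $f$. We extend $M$ to $\RR$, constant outside $[0,T]$, and set $\cG_s=\cG_0$ for $s<0$. Define
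$$V_{s,t}=\EE[\langle M\rangle_t-\langle M\rangle_s|\cG_s],\qquad\Gamma^\tau_s=\big|V_{s,s+\tau}-\EE[V_{s+\tau,s+2\tau}|\cG_s]\big| .$$
For $0\le s<t\le T$, $V_{s,t}$ is the variance of $\theta_t$ under $K_{s,t}(X_s)$. Both $V_{s,t}$ and $\Gamma^\tau_s=|2V_{s,s+\tau}-V_{s,s+2\tau}|$ are functions of $\Xi_s$ when $0\le s\le T$.

\subsection{The two halves of an interval.}
\begin{lemma}\label{halves}
There is $\pi_*\in(0,1]$, depending only on $C$, such that for every weight $F$
$$\liminf_{\tau\to0}\frac1\tau\int_0^{T-2\tau}\EE[F(\Xi_s)\Gamma^\tau_s]\,ds\ge\pi_*\,\nu(F).$$
\end{lemma}
\prf We may assume $\nu(F)>0$. Write $V_{t,t+\tau}=v_\tau(\Xi_t)$. Then $\int v_\tau d\nu_0=O(\tau)$ and $\int Fv_\tau d\nu_0=\tau\nu(F)+o(\tau)$. As in \eqref{ito}, we can replace $F(\Xi_s)$ by $F(s+\tau,X_s,W^{(s+\tau)})$. With $\Phi=Fy^2$, the quantity to be estimated becomes
\begin{equation}\label{gap}
\frac1\tau\,\E\int_{\tau\le t\le T-\tau}\Big|\Phi_{\mu_\tau}(e)-F(e)\int v_\tau(e+y)\mu_\tau(dy)\Big|\,\nu_0(de).
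\end{equation}
Take $p=1/2$. By Corollary \ref{cor}, there is $r$ with $|r|\le L\lambda$ and $S_F(r)\ge\nu(F)(L/L_*)^\gamma\tau$. Suppose that $\mu_\tau$ satisfies \eqref{cut}. By Lemma \ref{frozen}, Lemma \ref{besov} and Corollary \ref{cor}, the integral of the first term in \eqref{gap} is at least
$$\tau\nu(F)\big(\tfrac14(L/L_*)^\gamma-cL^{\gamma/2}\big)-o(\tau).$$
Since $\int|y|\mu_\tau(dy)=O(\tau^{1/4})$ and $F$ is Lipschitz, the integral of the second term is at most $\tau\nu(F)+o(\tau)$. Choose $L$, depending only on $C$, so that the factor in parentheses is at least $2$. The claim holds with $\pi_*=\pi_L$. \qed

\subsection{A set of times.}
Let $U$ be uniform on $[0,1]$, and let $\DD$ be the finite measure $\PP(d\omega)\,dU\,d\langle M\rangle_u$. The points of $U+2^{-n}\ZZ$ cut $\RR$ into the {\it intervals of level $n$}. Let $(s,t]$ be the one containing $u$, and set
$$Z_n=2^nV_{s,t},\qquad\Theta_n=\Gamma_s^{(t-s)/2}/V_{s,t}\in[0,1].$$
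Note that $Z_n>0$, $\DD$-a.e. Set $\beta_0=\pi_*^2/32$. The first step of the next proof is a martingale form of Kakutani's argument \cite{Ka}.

\begin{proposition}\label{large}
$\DD$-a.e., $Z_n\ge2^{\beta_0n}$ for infinitely many $n$.
\end{proposition}
\prf {\it Step 1.} Fix $U$. Let $\cP_n$ be generated by the sets $G\times(s,t]$, with $(s,t]$ of level $n$ and $G\in\cG_s$. On $\cP_n$, $Z_n$ is the density of $\PP(d\omega)\,d\langle M\rangle_u$ with respect to $\PP(d\omega)\,du$. The means of $Z_{n+1}/Z_n$ given $\cG_s$ on the two halves of $(s,t]$ are $1\pm\Theta_n$. By Jensen's inequality,
$$\DD\big[(Z_n/Z_{n+1})^{1/2}\,\big|\,\cP_n\big]\le\tfrac12\big(\sqrt{1+\Theta_n}+\sqrt{1-\Theta_n}\big)\le e^{-\Theta_n^2/8}.$$
So $(Z_0/Z_n)^{1/2}\exp(\frac18\sum_{k<n}\Theta_k^2)$ is a nonnegative supermartingale, and is a.e.\ bounded. Thus, $\DD$-a.e.,
\begin{equation}\label{hell}
\limsup\frac1n\log Z_n\ge\frac14\limsup\frac1n\sum_{k<n}\Theta_k^2 .
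\end{equation}

{\it Step 2.} Let $\Theta$ be a weak limit point of $(\Theta_n)$ in $L^2(\DD)$. We show that $\Theta\ge\pi_*/2$. Write $2\tau=2^{-n}$. If $h_s$ is bounded and $\cG_s$-measurable, and is evaluated at the left end of the interval containing $u$, then averaging over $U$ gives
\begin{equation}\label{offset}
\int h_s\Theta_n\,d\DD=\frac1{2\tau}\int\EE[h_s\Gamma^\tau_s]\,ds .
\end{equation}
The intervals containing a given time have vanishing $\DD$-measure as $n\to\infty$, and $\Xi_s\to\Xi_u$. So Lemma \ref{halves} gives $\int F(\Xi_u)\Theta\,d\DD\ge\frac12\pi_*\nu(F)$ for every weight. It remains to show that $\Theta$ is a function of $\Xi_u$.

The functions $\Theta_n$, and hence $\Theta$, belong to the closed span of the functions $J=\psi(U)\,\zeta\,1_{\{u>s_0\}}$. Here $\psi$ is continuous, $s_0\ge0$, and $\zeta$ is as in Lemma \ref{forget} at time $s_0$. So do the functions of $\Xi_u$. By \eqref{motoo},
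$$\DD[J|\Xi_u]=\Big(\int_0^1\psi\Big)\,\bar\zeta(\Xi_u)1_{\{u>s_0\}}.$$
As $\Theta_n$ is $2^{-n}$-periodic in $U$, replacing $\psi(U)$ by $\int_0^1\psi$ changes $\int J\Theta_nd\DD$ by $o(1)$. As $\Gamma^\tau_s$ is a function of $\Xi_s$, we can then replace $\zeta$ by $\bar\zeta(\Xi_s)$ in \eqref{offset}, for $s\ge s_0$. Letting $n\to\infty$ gives $\int J\Theta\,d\DD=\int\DD[J|\Xi_u]\,\Theta\,d\DD$. Hence $\Theta=\DD[\Theta|\Xi_u]\ge\pi_*/2$.

\smallskip
{\it Step 3.} Let $\mathcal B$ be the set where $\limsup\frac1n\sum_{k<n}\Theta_k^2\le\pi_*^2/8$. Step 2, the Cauchy--Schwarz inequality and Fatou's lemma give
$$\frac{\pi_*}2\,\DD(\mathcal B)\le\liminf\int_{\mathcal B}\frac1n\sum_{k<n}\Theta_k\,d\DD\le\frac{\pi_*}{\sqrt8}\,\DD(\mathcal B).$$
So $\DD(\mathcal B)=0$, and \eqref{hell} concludes. \qed

\begin{corollary}\label{time}
$\PP$-a.e., $d\langle M\rangle$ is carried by a set of Hausdorff dimension at most $1-\beta_0$.
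\end{corollary}
\prf The number of intervals of level $n$ with $Z_n\ge2^{\beta_0n}$ has integral at most $2^{(1-\beta_0)n}\nu(1)$ under $\PP$. So the set of times lying in infinitely many of them has dimension at most $1-\beta_0$. It carries $d\langle M\rangle$ for a.e.\ $U$, by Proposition \ref{large}. \qed

\subsection{A set in space-time.}
\begin{proposition}\label{space}
Almost surely, $\cD_{11}$ is carried by a set of Hausdorff dimension at most $d+1-\beta_0\gamma/6$.
\end{proposition}
\prf Set $\eta=\beta_0\gamma/(10d+4)$. At level $n$, set
$$\tau=2^{-n},\qquad\eps=\lambda^{1+\eta},\qquad\rho=\lambda^{1-\eta},\qquad h=\rho^3\le\tau .$$
Let $I=(s,t]\subset[0,T]$ be an interval of level $n$. For $j\in\lambda\ZZ^d$ and $u\in I$, let $m^j_u$ be the barycenter of $K_{s,u}(j)$. The {\it tube} $(I,j)$ is the set $\{(u,y);\ u\in I,\ |y-m^j_u|\le\rho\}$. Set
$$O_t(y)=\eps^{-2d}\int\!\!\int_{B(y,2\rho)^2}|\theta_t(x)-\theta_t(x')|^2dx\,dx',$$
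and say that the tube is {\it heavy} if $O_t(m^j_t)\ge\tau^{1-\beta_0}/4$.

\smallskip
{\it Step 1: $\DD$-a.e., $(u,X_u)$ lies in a heavy tube for infinitely many $n$.} Let $I$ contain $u$, let $j$ be the point nearest to $X_s$, and let $\mu=K_{s,t}(X_s)$. Let $\bar\theta_t$ be obtained by averaging $\theta_t$ on the cubes of the grid $\eps\ZZ^d$. We claim that, $\DD$-a.e., for $n$ large:
\begin{description}
\item[(a)] $\sup_I|X-m^j|\le\rho$, and $\mu$ gives mass at most $\tau$ to the complement of $B(m^j_t,\rho)$;
\item[(b)] $\mu(|\theta_t-\bar\theta_t|^2)\le V_{s,t}/8$.
\end{description}
The path $m^j$ is the conditional mean of a trajectory started from $j$ at time $s$. By Lemma \ref{two}(a) and Jensen's inequality, (a) fails with $\PP_x$-probability $O(\tau^{-1}\lambda^{p\eta})$, for every $p$ and uniformly in $x$. Also $(\EE_x\langle M\rangle_T^2)^{1/2}\le c(\EE_xf(X_T)^4)^{1/2}$ is integrable in $x$. By the Cauchy--Schwarz inequality, the $\DD$-measure of the set where (a) fails is summable in $n$.

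The event (b) is in $\cG_s$. So the $\DD$-measure of the set where it fails is at most $8\int\sum_I\E\|\theta_t-\bar\theta_t\|_2^2\,dU$. By Lemma \ref{besov} this is $O(\eps^\gamma/\tau)=O(\tau^\eta)$. The claim follows from the Borel--Cantelli lemma.

For $n$ large, $|\bar\theta_t-\bar\theta_t(m^j_t)|^2\le O_t(m^j_t)$ on $B(m^j_t,\rho)$. Thus
$$V_{s,t}\le\mu\big(|\theta_t-\bar\theta_t(m^j_t)|^2\big)\le V_{s,t}/4+2O_t(m^j_t)+8\|f\|_\infty^2\tau .$$
If $n$ is large and $V_{s,t}\ge\tau^{1-\beta_0}$, the tube is heavy. This happens infinitely often, by Proposition \ref{large}.

\smallskip
{\it Step 2: covering the heavy tubes.} The path $m^j-j$ is independent of $\theta_t$, and its law does not depend on $j$. It is a martingale with bracket at most $I\,du$, and $\sqrt h\le\rho$. So a tube is covered by $\mathcal N$ space-time cubes of side $h$, where $\mathcal N$ is a function of $m^j-j$ with $\E\mathcal N\le c(\tau/h)(\rho/h)^d$. For every $y\in\RR^d$,
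$$\sum_jO_t(j+y)\le c\,\eps^{-2d}(\rho/\lambda)^d\int_{|r|\le4\rho}\|D_r\theta_t\|_2^2\,dr .$$
Sum over $I$, average over $U$ and use Lemma \ref{besov}. By Markov's inequality, the mean number of cubes needed for all the heavy tubes of level $n$ is at most a constant times
$$\tau^{\beta_0-1}\cdot\frac\tau h\Big(\frac\rho h\Big)^d\cdot\eps^{-2d}\Big(\frac\rho\lambda\Big)^d\frac{\rho^{d+\gamma}}\tau\le\frac{\lambda^{\beta_0\gamma-(5d+2)\eta}}{h^{d+1}}=\frac{\lambda^{\beta_0\gamma/2}}{h^{d+1}}\le h^{-(d+1)+\beta_0\gamma/6}.$$
As $h$ decreases geometrically in $n$, the set of points lying in heavy tubes of infinitely many levels has a.s.\ dimension at most $d+1-\beta_0\gamma/6$. This set depends only on $W$ and $U$. By Step 1, it carries $\cD_{11}$ for a.e.\ $U$. \qed

\section{Proofs of the Theorems.}\label{end}
We take $\beta=\beta_0\gamma/6$.

\subsection{Proof of Theorems \ref{thm2} and \ref{thm3}}
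For $f_1,f_2\in C_c(\RR^d)$, Proposition \ref{rank} gives $\cD=G(t,x,W^{(t)})\tr\cD$, as well as Theorem \ref{thm3}. Proposition \ref{space} gives the bound on the dimension.

By the Kunita--Watanabe inequality, $\E\|\cD_{12}\|\le\|f_1\|_2\|f_2\|_2$. So general data give limits in total variation of such measures. Rank one is preserved by these limits, and a limit is carried by the union of the sets carrying the approximations. Theorem \ref{thm3} extends to $L^2$ by Lemma \ref{besov} and the Cauchy--Schwarz inequality. \qed

\subsection{Proof of Theorem \ref{thm1}}
Let $(M^i)_{i\ge1}$ enumerate the martingales $M^{f,T}$, stopped at $T$, with $T$ rational and $f$ in a countable subset of $C_c(\RR^d)$ dense in $C_0(\RR^d)$. For $s>0$, the law of $(W^{(s)},X_{s+\cdot})$ under $\PP_x$ is absolutely continuous with respect to $\PP$. Propositions \ref{cont} and \ref{rank} and Corollary \ref{time} therefore hold under $\PP_x$ after time $s$. Letting $s\to0$, we get that the $M^i$ are continuous, that the brackets of any two of them form a matrix of rank at most one, and that each $d\langle M^i\rangle$ is carried by a set of dimension at most $1-\beta$.

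Let $\mathcal H$ be the closed space spanned by $L^2(\sigma(W))$ and by the stochastic integrals with respect to the $M^i$. Let $0=t_0<t_1<\cdots$ be rational. If $Z$ is a bounded function of $(W,X_{t_0},\dots,X_{t_{k-1}})$, then
$$Zf(X_{t_k})=Z\,K_{t_{k-1},t_k}f(X_{t_{k-1}})+\int_{t_{k-1}}^{t_k}Z\,dM^{f,t_k}.$$
The first term on the right is a function of the same variables as $Z$. By induction on $k$ and density, $\mathcal H=L^2(\cG_\infty)$. So all square integrable martingales are continuous, and (i) follows by approximation in $L^1$.

Choose $\eps_i>0$ so that $A=\sum\eps_i\langle M^i\rangle$ is integrable. Let $G_{ij}$ be a predictable density of $d\langle M^i,M^j\rangle$ with respect to $dA$. Then $G_{ij}^2=G_{ii}G_{jj}$ and $\sum\eps_iG_{ii}=1$, $dA$-a.e. Let $k(u)$ be the first index with $G_{kk}(u)>0$, and set
$$N=\sum_k\int1_{\{k(u)=k\}}G_{kk}^{-1/2}\,dM^k_u .$$
Then $\langle N\rangle=A$. The martingale $M^i-M^i_0-\int G_{ik}G_{kk}^{-1/2}dN$, where $k=k(u)$, has bracket $\int(G_{ii}-G_{ik}^2/G_{kk})dA=0$. This proves (ii), and the bound on the dimension in (iii).

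Finally, let $s<t\le s+1$ be rational. On the event $\{A_s=A_t\}$ we have $K_{s,t}f(X_s)=f(X_t)$ for all $f$ in our dense set, so $K_{s,t}(X_s)$ is a Dirac mass. By Lemma \ref{two}(b), this has probability zero. Hence $A$ is strictly increasing. \qed

\end{document}
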